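# Invariant jet differentials are not finitely generated, and the Popov–Pommerening conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two finite generation problems for graded unipotent groups, both negatively. First, Demailly's algebra of invariant jet differentials of order $k$ in dimension $n$ is not finitely generated for any $n\ge2$ and $k\ge8$. It needs a new generator in every weight $9d+2$ with $d\ge 1$. Second, in every characteristic, $\mathrm{SL}_{20}$ contains a product of commuting root subgroups whose invariants on a $100$-dimensional $\mathrm{SL}_{20}$-module are not finitely generated.

## 1. Introduction

The $\hat U$-theorem of Bérczi, Doran, Hawes and Kirwan [BDHK] constructs projective quotients by graded unipotent groups $\hat U=U\rtimes\mathbb G_m$, under a condition on stabilizers. It also gives finitely generated invariants once the linearization is twisted to be *well adapted*. Modin [Mo] reproved the existence of these quotients over any affine Noetherian base and extended it to $\Theta$-strata.

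These theorems leave open whether the full algebra of $U$-invariants is finitely generated. This fails for general unipotent actions, by Nagata [Na]. It has long been expected to hold for two natural classes of graded unipotent groups: reparametrization groups of jets, and unipotent subgroups of reductive groups normalized by a maximal torus. We show that it fails for both.

### 1.1. Invariant jet differentials

Let
$$\mathcal P^n_k=\mathbb C[f_i^{(j)}:1\le i\le n,\ 1\le j\le k].$$
For a holomorphic germ $f$ with values in $\mathbb C^n$, write $F[f]$ for the function obtained by substituting the derivatives of $f$ into $F\in\mathcal P^n_k$. We call $F$ an *invariant jet differential of weight $m$* if
$$F[f\circ\varphi]=(\varphi')^m\cdot F[f]\circ\varphi \tag{1}$$
for all $f$ and all local biholomorphisms $\varphi$ of $\mathbb C$. These polynomials form a space $E^n_{k,m}$, and
$$E^n_k=\bigoplus_{m\ge0}E^n_{k,m}=(\mathcal P^n_k)^{\mathbb U_k},\qquad E^n_{k,0}=\mathbb C.$$
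Here $\mathbb U_k$ is the group of $k$-jets $t+a_2t^2+\dots+a_kt^k$ under composition.

Demailly [De] introduced $E_k^n$ in his approach to the Kobayashi and Green–Griffiths conjectures. Its finite generation is known as Demailly's conjecture (see [BK2]). The action of $\mathbb U_k$ was the original motivation for the invariant theory of graded unipotent groups [BK3].

**Previous results.** Finite generation is known for $k\le4$ and all $n$, and for $(n,k)=(2,5)$, by work of Demailly, Rousseau [Rou] and Merker [Me1, Me2]. A proof for all $n$ and $k$ was proposed in [BK1]. Its authors reported gaps in it and proposed another proof in the preprint [BK2]. Their later paper [BK3] proves finite generation after a well-adapted twist. The following theorem shows that the untwisted statement claimed in [BK1, BK2] is false.

**Theorem A.** *Let $\kappa(t)=(t^2,t^3)$. For every $d\ge1$ there is $F_d\in E^2_{8,\,9d+2}$ with $F_d[\kappa]=t^2$. For all $n\ge2$ and $k\ge8$, the element $F_d$ does not lie in the subalgebra of $E^n_k$ generated by the elements of weight less than $9d+2$.*

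*In particular, $E^n_k$ is not finitely generated for any $n\ge2$ and $k\ge8$.*

**Corollary B.** *Let $n\ge2$ and $k\ge8$.*

1. *The algebra $\mathbb C[\mathrm{SL}_k]^{\mathbb U_k}$ is not finitely generated. That is, $\mathbb U_k$ is not a Grosshans subgroup of $\mathrm{SL}_k$.*
2. *The fibre of the $k$-th Demailly–Semple tower over a point of an $n$-dimensional manifold is not a Mori dream space.*
3. *Let $\hat U=\mathbb U_k\rtimes\mathbb G_m$ act on $\operatorname{Proj}\mathcal P^n_k=\mathbb P^{nk-1}$. Twist the linearization of $\mathcal O(1)$ by the rational character $\chi$, normalized so that the invariants are spanned by the elements of $E^n_k$ whose weight is $\chi$ times their degree. For $\chi=9/4$, the algebra of invariants is not finitely generated.*

In (3), $\mathbb U_k$ acts freely on the open Białynicki-Birula stratum $\{f'\neq0\}$, so the stabilizer hypothesis of the $\hat U$-theorem holds. The adapted characters are those with $1<\chi<2$. Thus some restriction on the linearization is necessary even in the motivating example of the theory.

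Theorem A also extends to jets of maps $\mathbb C^p\to\mathbb C^n$ for every $p<n$ (Proposition 3.1).

### 1.2. The Popov–Pommerening conjecture

In the late 1970s, Popov and Pommerening made the following conjecture (see [Be, Conjecture 1.1]). Let $G$ be reductive and let $H\subset G$ be an observable subgroup, for instance a unipotent one, normalized by a maximal torus. Then $\Bbbk[X]^H$ should be finitely generated for every affine $G$-variety $X$.

**Previous results.** The conjecture holds for unipotent radicals of parabolic subgroups, by Hochschild–Mostow and Grosshans (see [Gr]). Pommerening [Po] proved it for a class of subgroups of $\mathrm{GL}_N$. Tan proved it in types $A_1,\dots,A_4$, $B_2$ and $G_2$. Bérczi [Be] proved it for left or right Borel-regular subgroups of $\mathrm{SL}_N$ and for some subgroups of other classical groups. See [Be] for the history.

Let $\Bbbk$ be an algebraically closed field of any characteristic and let $V=\Bbbk^{20}$. Let $H\subset\mathrm{SL}_{20}$ consist of the matrices
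$$\begin{pmatrix}1_{10}&M\\0&1_{10}\end{pmatrix},\qquad M=\begin{pmatrix}0_{2\times2}&B\\B'&T\end{pmatrix}, \tag{2}$$
where $B$ is any $2\times8$ matrix, $B'$ is any $8\times2$ matrix, and $T$ is a diagonal $8\times8$ matrix. The group $H$ is a product of $40$ commuting root subgroups, so the diagonal torus normalizes it.

**Theorem C.** *For $W=V^{\oplus3}\oplus(V^*)^{\oplus2}$, the algebra $\Bbbk[W]^H$ is not finitely generated. The Popov–Pommerening conjecture is false, in every characteristic, for $\mathrm{SL}_N$, $\mathrm{Sp}_{2N}$, $\mathrm{SO}_{2N}$ and $\mathrm{SO}_{2N+1}$ whenever $N\ge20$.*

### 1.3. Method and scope

Both proofs construct an infinite family of invariants approaching a limit that no invariant attains. This pattern goes back to Nagata [Na], and appears in the examples of Roberts [Rob] and Daigle–Freudenburg [DF]. As in the work of Nagata, Steinberg [St] and Totaro [To], the underlying geometry is a curve of arithmetic genus one carrying a non-torsion line bundle of degree zero.

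The new point in Theorem A is that such a curve, a cuspidal one, appears when the derivatives $d^4y/dx^4,\dots,d^8y/dx^8$ are expanded at a ramification point of $x$. The new point in Theorem C is that a generic stabilizer of $H$ is one of the groups of Nagata and Mukai [Mu].

The proofs of Theorems A and C are self-contained. We do not decide Demailly's problem for $n=2$ and $k=6,7$, or for $n\ge3$ and $k=5,6,7$. We do not claim that $20$ is minimal in Theorem C.

## 2. Proof of Theorem A

### 2.1. Invariants vanish at singular jets

The first assertion below is closely related to Demailly's description of base loci on the Semple tower [De, §7].

**Lemma 2.1.** *Let $F\in E^n_{k,m}$ with $m\ge1$, and let $f$ be a holomorphic germ at $0$ with $f'(0)=0$. Then $F[f]$ vanishes at $0$. If $m\ge2$, it vanishes to order at least $2$.*

*Proof.* Put $G=F[f]=G_0+G_1t+\cdots$ and $h=f'/t$. The germ $h$ is holomorphic. Near a point $t\ne0$, apply (1) to $\varphi_\varepsilon(t)=t+\varepsilon/t$ and differentiate at $\varepsilon=0$. This gives
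$$\sum_{i,j}\frac{\partial F}{\partial f_i^{(j)}}[f]\;h_i^{(j)}=\frac{G'}{t}-\frac{mG}{t^2}.$$
The left side is holomorphic at $0$. The polar part of the right side is
$$-mG_0\,t^{-2}+(1-m)G_1\,t^{-1},$$
so both coefficients vanish. ∎

### 2.2. A test for polynomiality

Take $n=2$ and write $f=(x,y)$. Set
$$D=\frac1{x'}\frac d{dt},\qquad Y_j=D^jy\in\mathcal P^2_j[1/x'].$$
Thus $Y_j$ is $d^jy/dx^j$. It satisfies (1) with $m=0$ wherever $x'\ne0$.

**Lemma 2.2.** *Let $\Phi$ be a polynomial in $Y_1,\dots,Y_8$, and let $m\ge0$. Suppose that $z^m\,\Phi[z^2,y(z)]$ is holomorphic at $z=0$ for every holomorphic germ $y(z)$. Then $(x')^m\Phi\in E^2_{8,m}$.*

*Proof.* It suffices to show that $(x')^m\Phi$ is a polynomial, since (1) then follows by density.

Suppose instead that $(x')^m\Phi=N/(x')^r$, where $r\ge1$ and $N$ is a polynomial not divisible by $x'$. There is an $8$-jet with $x'=0$, $x''\ne0$ and $N\ne0$. Represent it by a polynomial curve $(x(t),y(t))$ with $x(0)=0$. Along this curve, $(x')^m\Phi$ has a pole at $t=0$.

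On the other hand, there is a local coordinate $z=z(t)$ with $x=z^2$. Write $y(t)=\tilde y(z(t))$. By invariance of $\Phi$,
$$(x')^m\Phi[x,y]=(2z'(t))^m\cdot z^m\Phi[z^2,\tilde y(z)].$$
This is holomorphic by hypothesis, a contradiction. ∎

### 2.3. Five derivatives at a ramification point

Write $(\alpha)_j=\alpha(\alpha-1)\cdots(\alpha-j+1)$. If $x=z^2$ and $y=\sum_{r\ge0}b_rz^r$, then
$$Y_j=\sum_{r\ge0}b_r\,(r/2)_j\,z^{r-2j}.$$
For $j\ge4$ the terms with $r=0,2,4,6$ vanish. Moreover,
$$\frac{(1/2)_j}{(3/2)_j}=\frac{3-2j}{3},\qquad \frac{(5/2)_j}{(3/2)_j}=\frac5{5-2j}.$$
Put $Z_i=Y_{6+i}/(3/2)_{6+i}$. For $-2\le i\le2$ we obtain
$$Z_i=z^{-11-2i}\,w_i(z),\qquad w_i(z)=-\frac{b_1}{3}(9+2i)+b_3z^2-\frac{5b_5}{7+2i}\,z^4+O(z^6). \tag{3}$$

Give $\mathbb C^5$ the coordinates $u_{-2},\dots,u_2$, and set
$$v=(5,7,9,11,13),\qquad e=(1,1,1,1,1),\qquad g=\left(\tfrac13,\tfrac15,\tfrac17,\tfrac19,\tfrac1{11}\right).$$
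Call a holomorphic germ $w(z)$ in $\mathbb C^5$ an *admissible arc* if
$$w(z)=\beta v+\gamma z^2e+\delta z^4g+O(z^6)$$
for some $\beta,\gamma,\delta\in\mathbb C$. The arcs in (3) are admissible.

Let $R_d$ be the span of the monomials $u_{i_1}\cdots u_{i_d}$ with $i_1+\dots+i_d=0$. For $P\in R_d$, formula (3) gives
$$P(Z_{-2},\dots,Z_2)=z^{-11d}\,P(w(z)). \tag{4}$$

**Proposition 2.3.** *For every $d\ge1$ there is $P_d\in R_d$ such that $P_d(e)=1$ and $P_d(w(z))=O(z^{2d-2})$ for every admissible arc $w$.*

### 2.4. Proof of Proposition 2.3

**Step 1: a quadric and a cubic that vanish to high order.** Consider the classical invariants of the binary quartic,
$$I=u_{-2}u_2-4u_{-1}u_1+3u_0^2,\qquad J=\det\begin{pmatrix}u_{-2}&u_{-1}&u_0\\u_{-1}&u_0&u_1\\u_0&u_1&u_2\end{pmatrix},$$
and put $K=36J+u_0I$. Then $I\in R_2$ and $K\in R_3$.

Let $\Pi$ be the plane of arithmetic progressions $(a-2b,\,a-b,\,a,\,a+b,\,a+2b)$. It is spanned by $e$ and $v$. On $\Pi$ we have
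$$I=(a^2-4b^2)-4(a^2-b^2)+3a^2=0.$$
Also $J=0$ on $\Pi$, because the middle row of the matrix is the mean of the other two. Hence $K=0$ on $\Pi$.

The differentials at $v$ are
$$dI_v=(13,-44,54,-28,5),\qquad dJ_v=(-4,16,-24,16,-4),$$
$$dK_v=36\,dJ_v+9\,dI_v=9\,(-3,20,-42,36,-11).$$
In particular,
$$dK_v(g)=9\,(-1+4-6+4-1)=0.$$

An admissible arc differs from the arc $\beta v+\gamma z^2e$, which lies in $\Pi$, by $\delta z^4g+O(z^6)$. Taylor expansion therefore gives
$$I(w(z))=O(z^4),\qquad K(w(z))=\beta^2\delta\,dK_v(g)\,z^4+O(z^6)=O(z^6). \tag{5}$$

**Step 2: local coordinates.** Put
$$S_2=u_0^2-u_{-1}u_1\in R_2,\qquad S_3=\tfrac14\,(u_{-1}^2u_2-u_1^2u_{-2})\in R_3.$$
Their restrictions to $\Pi$ are $b^2$ and $b^3$. The three functions
$$\xi=\frac{S_2}{u_0^2}-\frac4{81},\qquad \eta=\frac I{u_0^2},\qquad \zeta=\frac K{u_0^3}$$
vanish at $v$.

The torus $(\mathbb C^*)^2$ acts on $\mathbb C^5$ by $u_i\mapsto\sigma\tau^iu_i$. It fixes $P/u_0^r$ for every $P\in R_r$, and so it fixes $\xi,\eta,\zeta$. Each orbit in $\{u_0u_1\ne0\}$ meets the slice
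$$\Sigma=\{u_0=9,\ u_1=11\}$$
in exactly one point. This defines a holomorphic retraction onto $\Sigma$, and $v\in\Sigma$.

In the coordinates $(u_{-2},u_{-1},u_2)$ on $\Sigma$, the differentials of $\xi,\eta,\zeta$ at $v$ are nonzero multiples of
$$(0,1,0),\qquad(13,-44,5),\qquad(-3,20,-11).$$
These vectors have determinant $128$, so $\xi,\eta,\zeta$ are local coordinates on $\Sigma$ at $v$. Consequently, for every $P\in R_r$ there is a unique convergent power series $\hat P$ such that
$$P/u_0^r=\hat P(\xi,\eta,\zeta)$$
near $v$ in $\mathbb C^5$.

**Step 3: interpolation on $\Pi$.** For $P\in R_r$ put
$$\bar P(s)=P(1-2s,\,1-s,\,1,\,1+s,\,1+2s),\qquad s_0=2/9.$$
Note that $\bar P(0)=P(e)$. The line $s\mapsto9(1-2s,\dots,1+2s)$ passes through $v$ at $s=s_0$. On it, $\eta=\zeta=0$, and $\xi=s^2-s_0^2$ is a local coordinate at $s_0$. Thus
$$\hat P(s^2-s_0^2,0,0)=\bar P(s).$$
Since $\bar u_0=1$, $\bar S_2=s^2$ and $\bar S_3=s^3$, every polynomial in $s$ of degree at most $r$ with no linear term is $\bar P$ for some $P\in R_r$. This has two consequences.

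**(a)** *There is $P\in R_d$ with $P(e)=1$ and $\hat P(\xi,0,0)\equiv0\pmod{\xi^{d-1}}$.*

Indeed, take
$$\bar P=(1-s/s_0)^{d-1}\bigl(1+(d-1)s/s_0\bigr),$$
which has no linear term.

**(b)** *For $r\ge2$, the map $R_r\to\mathbb C[[\xi]]/(\xi^{r-1})$, $Q\mapsto\hat Q(\xi,0,0)$, is surjective.*

Indeed, represent a class modulo $(s-s_0)^{r-1}$ by a polynomial $h(s)$ of degree at most $r-2$. Then
$$h(s)-h'(0)\,s\,(1-s/s_0)^{r-1}$$
represents the same class, has degree at most $r$, and has no linear term.

**Step 4: successive correction.** For $P\in R_d$ write
$$\hat P=\sum_{\mu,\nu\ge0}c_{\mu\nu}(\xi)\,\eta^\mu\zeta^\nu.$$
We construct $P\in R_d$ with $P(e)=1$ and
$$c_{\mu\nu}\equiv0\pmod{\xi^{r-1}}\quad\text{whenever } r:=d-2\mu-3\nu\ge2. \tag{6}$$

Start with the polynomial from (a), which satisfies (6) for $(\mu,\nu)=(0,0)$. Treat the finitely many remaining pairs one at a time, in order of nondecreasing $\mu+\nu$. At the pair $(\mu,\nu)$, use (b) to choose $Q\in R_r$ with
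$$\hat Q(\xi,0,0)\equiv c_{\mu\nu}\pmod{\xi^{r-1}},$$
and replace $P$ by $P-I^\mu K^\nu Q\in R_d$.

This subtracts $\eta^\mu\zeta^\nu\hat Q$ from $\hat P$, so it establishes (6) for $(\mu,\nu)$. It changes $c_{\mu'\nu'}$ only when $\mu'\ge\mu$ and $\nu'\ge\nu$, so it does not disturb the pairs already treated. It does not change $P(e)$, because $I(e)=K(e)=0$.

Let $P_d$ be the final polynomial. By (6), every monomial $\xi^\lambda\eta^\mu\zeta^\nu$ occurring in $\hat P_d$ satisfies
$$\lambda+2\mu+3\nu\ge d-1. \tag{7}$$

Now let $w$ be an admissible arc. If $\beta=0$, then $w=O(z^2)$, so $P_d(w)=O(z^{2d})$. If $\beta\ne0$, we may rescale so that $\beta=1$. Then $w=v+O(z^2)$, and together with (5) this gives
$$\xi=O(z^2),\qquad\eta=O(z^4),\qquad\zeta=O(z^6)$$
along $w$. By (7), $P_d(w)=O(z^{2d-2})$. ∎

For example, one may take $P_1=u_0$ and $P_2=\frac14(81u_{-1}u_1-77u_0^2)$.

### 2.5. End of the proof

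Define
$$F_d=(x'/2)^{9d+2}\,P_d(Z_{-2},\dots,Z_2).$$
By (4) and Proposition 2.3, on every curve $(z^2,y(z))$ the function $P_d(Z)$ has a pole of order at most
$$11d-(2d-2)=9d+2.$$
Lemma 2.2 gives $F_d\in E^2_{8,\,9d+2}$.

On the cusp $\kappa$ we have $z=t$, $x'/2=t$ and $w=t^2e$. Hence
$$F_d[\kappa]=t^{9d+2}\cdot t^{-11d}\cdot t^{2d}P_d(e)=t^2.$$

Let $n\ge2$ and $k\ge8$. Regard $F_d$ as an element of $E^n_k$, and $\kappa$ as the curve $(t^2,t^3,0,\dots,0)$. Suppose that $F_d$ lies in the subalgebra generated by the elements of smaller weight. Then it is a sum of products of two homogeneous invariants whose weights are positive and add up to $9d+2$.

In each product, at least one factor has weight at least $2$. By Lemma 2.1, each product vanishes to order at least $3$ on $\kappa$. This contradicts $F_d[\kappa]=t^2$, and proves Theorem A. ∎

## 3. Consequences

### Proof of Corollary B

(1) The action of $\mathbb U_k$ on jets is the restriction of the action of $\mathrm{SL}_k$ on $n$ copies of $\mathbb C^k$. The transfer principle [Gr] gives
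$$E^n_k\cong\bigl(\mathbb C[\mathrm{SL}_k]^{\mathbb U_k}\otimes\mathcal P^n_k\bigr)^{\mathrm{SL}_k}.$$
If $\mathbb C[\mathrm{SL}_k]^{\mathbb U_k}$ were finitely generated, then $E^n_k$ would be too, by Hilbert's finiteness theorem.

(2) Let $\mathcal R$ be the fibre and $\mathcal O_{\mathcal R}(1)$ its tautological line bundle. Demailly's direct image formula [De, Theorem 6.8] identifies $\bigoplus_{m\ge0}H^0(\mathcal R,\mathcal O_{\mathcal R}(m))$ with $E^n_k$. On a Mori dream space, the section ring of every line bundle is finitely generated [HK].

(3) The function $Z_i$ is homogeneous of ordinary degree $-5-i$ in the jet variables. So $F_d$ has degree $4d+2$.

Formula (3) also holds for $i=-3$, with error $O(z^5)$. Hence $(w_{-3},\dots,w_1)$ is an arithmetic progression modulo $z^4$. It follows that $I(Z_{-3},\dots,Z_1)=O(z^{-18+4})$ on every curve $(z^2,y(z))$. By Lemma 2.2,
$$G=(x')^{14}\,I(Z_{-3},\dots,Z_1)$$
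is an invariant of weight $14$, and its degree is $6$. It is nonzero because the $Y_j$ are algebraically independent.

The product $G^5F_d$ has weight $9(d+8)$ and degree $4(d+8)$, so it is an invariant for $\chi=9/4$. Let $\operatorname{ord}$ denote the order of vanishing along the linear subspace $\{f'=0\}$ of the space of jets. Since $F_d[\kappa]=t^2$, we have $\operatorname{ord}F_d\le2$. Thus $\operatorname{ord}(G^5F_d)$ is bounded independently of $d$.

By Lemma 2.1, every invariant of positive weight has $\operatorname{ord}\ge1$. If the algebra were generated in weights at most $m_0$, its elements of weight $m$ would have $\operatorname{ord}\ge m/m_0$. This is a contradiction. ∎

### Jets with a higher-dimensional source

Let $E^{p,n}_{k,m}$ be the space of polynomials $F$ in the partial derivatives of orders $1,\dots,k$ of a map $f:\mathbb C^p\to\mathbb C^n$ such that
$$F[f\circ\varphi]=(\det\varphi')^m\cdot F[f]\circ\varphi$$
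for all local biholomorphisms $\varphi$ of $\mathbb C^p$. Their direct sum over $m$ is the generalized Demailly–Semple algebra (see [PR, BK1]).

**Proposition 3.1.** *For $1\le p<n$ and $k\ge8$, the algebra $\bigoplus_{m\ge0}E^{p,n}_{k,m}$ is not finitely generated.*

*Proof.* Call the first $p+1$ components of $f$ by the names $x,x_2,\dots,x_p,y$. Put
$$\Delta=\frac{\partial(x,x_2,\dots,x_p)}{\partial(t_1,\dots,t_p)},\qquad Dh=\frac1\Delta\,\frac{\partial(h,x_2,\dots,x_p)}{\partial(t_1,\dots,t_p)}.$$
Define $Y_j=D^jy$ and $Z_i$ as before, and set $F_d=(\Delta/2)^{9d+2}P_d(Z)$. This rational function has the required transformation law, and its only possible pole is the irreducible hypersurface $\Delta=0$.

Take $f$ with $f(0)=0$ whose jet is a general point of that hypersurface. Then $\Gamma=\{x_2=\dots=x_p=0\}$ is a smooth curve germ, and $x|_\Gamma=z^2$ for a local coordinate $z$. Moreover, $\Delta|_\Gamma$ is $z$ times a unit. The derivation $D$ is tangent to $\Gamma$ and restricts to $d/dx$. So $F_d[f]|_\Gamma$ is holomorphic, by (4) and Proposition 2.3. As in Lemma 2.2, it follows that $F_d$ is a polynomial.

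Now take $x=t_1^2$, $y=t_1^3$, $x_i=t_i$, and all other components zero. Then $F_d[f]=t_1^2$. Since $t_1^{-1}\partial f/\partial t_1$ is holomorphic, the proof of Lemma 2.1 applies with $\varphi_\varepsilon=(t_1+\varepsilon/t_1,t_2,\dots,t_p)$. It shows that $F[f]$ is divisible by $t_1$ when $m\ge1$, and by $t_1^2$ when $m\ge2$. We conclude as in §2.5. ∎

## 4. Proof of Theorem C

Suppose that $\Bbbk[W]^H$ is finitely generated.

### 4.1. Reduction to a generic stabilizer

Write a point of $W=V^{\oplus2}\oplus(V^*)^{\oplus2}\oplus V$ as
$$\begin{pmatrix}X'\\X\end{pmatrix},\qquad\begin{pmatrix}\Omega&\Omega'\end{pmatrix},\qquad\begin{pmatrix}\mathbf y\\\mathbf x\end{pmatrix}.$$
Here $X,X'$ are $10\times2$ matrices, $\Omega,\Omega'$ are $2\times10$ matrices, and $\mathbf x,\mathbf y\in\Bbbk^{10}$. The element (2) fixes $X,\Omega,\mathbf x$ and acts by
$$X'\mapsto X'+MX,\qquad\Omega'\mapsto\Omega'-\Omega M,\qquad\mathbf y\mapsto\mathbf y+M\mathbf x.$$

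Let $L$ be an algebraic closure of $\Bbbk(X,\Omega)$. The ring of invariants is the kernel of the difference between the coaction and the trivial coaction. That difference is $\Bbbk[X,\Omega]$-linear, and $L$ is flat over $\Bbbk[X,\Omega]$. Hence
$$\Bbbk[W]^H\otimes_{\Bbbk[X,\Omega]}L=L[X',\Omega',\mathbf x,\mathbf y]^{H_L}, \tag{8}$$
and this $L$-algebra is finitely generated.

Identify $H_L$ with the vector space of matrices $M$. It acts on the $(X',\Omega')$-space $L^{40}$ by translations, through the linear map
$$\rho(M)=(MX,-\Omega M).$$
Let $S=\ker\rho$. Choose linear complements $H_L=S\oplus S'$ and $L^{40}=\rho(S')\oplus N$. The action map
$$S'\times(N\times V_L)\longrightarrow L^{40}\times V_L$$
is an isomorphism of varieties. On its source, $S'$ acts by translation on the first factor, and $S$ acts only on $V_L$. So (8) is isomorphic to $L[N]\otimes_LL[V_L]^S$. Its quotient $L[V_L]^S$ is therefore finitely generated.

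We now compute $S$. Write
$$X=\begin{pmatrix}1_2\\A\end{pmatrix}X_0,\qquad\Omega=\Omega_0\begin{pmatrix}1_2&\Theta\end{pmatrix},\qquad X_0,\Omega_0\in\mathrm{GL}_2(L).$$
The entries of the $8\times2$ matrix $A$ and the $2\times8$ matrix $\Theta$ are algebraically independent over $\Bbbk$. The equations $MX=0$ and $\Omega M=0$ read
$$BA=0,\qquad B'+TA=0,\qquad\Theta B'=0,\qquad B+\Theta T=0.$$
Equivalently, $\Theta TA=0$ and
$$M=\begin{pmatrix}-\Theta\\1_8\end{pmatrix}T\begin{pmatrix}-A&1_8\end{pmatrix}. \tag{9}$$
Let $\pi_i\in\operatorname{Mat}_2(L)=L^4$ be the product of the $i$-th column of $\Theta$ and the $i$-th row of $A$. Writing $T=\operatorname{diag}(t_1,\dots,t_8)$, we get
$$S\cong\Bigl\{t\in L^8:\ \sum_it_i\pi_i=0\Bigr\}.$$

Split $\mathbf x=(\mathbf x_0,\mathbf x_1)$ and $\mathbf y=(\mathbf y_0,\mathbf y_1)$ into blocks of sizes $2$ and $8$. Use the following linear coordinates on $V_L$:
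$$x=\mathbf x_1-A\mathbf x_0,\qquad y=\mathbf y_1,\qquad\mathbf x_0,\qquad\mathbf y_0+\Theta\mathbf y_1.$$
By (9), the last two blocks are $S$-invariant. On the first two, $S$ acts by Nagata's formula
$$x_i\mapsto x_i,\qquad y_i\mapsto y_i+t_ix_i.$$
It follows that
$$\mathcal N=L[x_1,\dots,x_8,y_1,\dots,y_8]^S$$
is finitely generated.

For eight very general points of $\mathbb P^3_{\mathbb C}$, Mukai [Mu] showed that the corresponding ring is not finitely generated. We give a direct proof for our points, valid in every characteristic.

### 4.2. An elliptic curve through the eight points

The points $[\pi_i]$ lie on the quadric $\mathcal Q=\mathbb P^1\times\mathbb P^1\subset\mathbb P^3$ of rank one matrices. By algebraic independence, their tuple lies over the generic point of $\mathcal Q^8_\Bbbk$.

**Lemma 4.1.** *The points $[\pi_i]$ are distinct and lie on a smooth genus one curve $C=\{Q_1=Q_2=0\}$, a complete intersection of two quadrics. If $\Gamma=\sum_i[\pi_i]$, then the degree zero line bundle $\mathcal M=\mathcal O_C(2)(-\Gamma)$ is not torsion.*

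*Proof.* Let $O\subset\mathcal Q^8_\Bbbk$ be the open set of tuples of distinct points that lie on exactly one curve of bidegree $(2,2)$, this curve being smooth. Such a curve has genus one and is cut out on $\mathcal Q$ by a second quadric. For $m\ge1$, the subset $O_m\subset O$ where $\mathcal M^{\otimes m}$ is nontrivial is open, by semicontinuity.

To see that $O_m$ is nonempty, take any smooth $(2,2)$-curve over $\Bbbk$. Its Jacobian has finitely many $m$-torsion points, so we can choose eight distinct points on it with $\mathcal M^{\otimes m}$ nontrivial. Then $H^0(\mathcal M)=0$, so no other $(2,2)$-curve contains these points.

Thus the generic point of $\mathcal Q^8_\Bbbk$ lies in every $O_m$. ∎

A plane meets $C$ in at most four points, so any seven of the $\pi_i$ span $L^4$.

For $d\ge0$ and $m\in\mathbb Z$, let $\mathcal I_{d,m}$ be the space of forms of degree $d$ on $\mathbb P^3_L$ having multiplicity at least $m$ at all eight points.

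**Lemma 4.2.** *Let $m\ge1$.*

1. *If $\Phi\in\mathcal I_{d,m}$ and $\Phi|_C\ne0$, then $d>2m$.*
2. *There is $\Phi\in\mathcal I_{2m+1,m}$ with $\Phi|_C\ne0$.*

*Proof.* (1) The restriction of $\Phi$ gives a nonzero section of $\mathcal O_C(d)(-m\Gamma)$. This bundle has degree $4d-8m$, so $d\ge2m$. If $d=2m$, it is the nontrivial degree zero bundle $\mathcal M^{\otimes m}$, which has no nonzero section.

(2) For $r\ge0$, the bundle $\mathcal O_C(2r+1)(-r\Gamma)$ has degree $4$. It therefore has nonzero sections and vanishing $H^1$. Also $C$ is projectively normal, being a smooth complete intersection. We obtain two facts:

- There is a form $\Phi$ of degree $2m+1$ whose restriction to $C$ is nonzero and vanishes on $m\Gamma$.
- Forms of degree $2r+1$ restrict surjectively to the subscheme $r\Gamma\subset C$.

Choose a linear form $\ell$ that is nonzero at the eight points. At each $[\pi_i]$, complete $\eta=Q_1/\ell^2$ and $\zeta=Q_2/\ell^2$ to local parameters $\xi_i,\eta,\zeta$. Expand
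$$\Phi/\ell^{2m+1}=\sum_{\mu,\nu\ge0}c^{\,i}_{\mu\nu}(\xi_i)\,\eta^\mu\zeta^\nu$$
in the completed local ring. Membership in $\mathcal I_{2m+1,m}$ means that
$$c^{\,i}_{\mu\nu}\equiv0\pmod{\xi_i^{\,r}}\quad\text{for all } i,\ \text{whenever } r:=m-\mu-\nu\ge1.$$

For the form $\Phi$ above, this holds when $(\mu,\nu)=(0,0)$. Treat the other pairs in order of nondecreasing $\mu+\nu$. At $(\mu,\nu)$, the second fact provides a form $\Psi$ of degree $2r+1$ such that $(\Psi/\ell^{2r+1})|_C$ agrees with $c^{\,i}_{\mu\nu}$ modulo $\xi_i^{\,r}$ at all eight points. Subtract $Q_1^\mu Q_2^\nu\Psi$ from $\Phi$. This establishes the condition for $(\mu,\nu)$ and changes neither the earlier coefficients nor $\Phi|_C$. ∎

### 4.3. The contradiction

We use the description of $\mathcal N$ due to Nagata and Mukai. Put
$$w=\sum_i\pi_i\,y_i/x_i,$$
a vector with four components. The group $S$ acts by translations on the ratios $y_i/x_i$, so
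$$L[x^{\pm1},y]^S=L[x^{\pm1}][w].$$

The ring $\mathcal N$ is graded by the degree in each pair $(x_i,y_i)$ and by the total degree in $y$. Its homogeneous elements are the expressions $x_1^{c_1}\cdots x_8^{c_8}\,\Phi(w)$, with $\Phi$ a form, that are polynomials in $x$ and $y$.

If $\Phi\neq0$ has degree $d$, then for generic $w'$ the polynomial $\Phi(s\pi_i+w')$ has degree $d-\operatorname{mult}_{[\pi_i]}\Phi$ in $s$. The other seven $\pi_j$ span $L^4$, so this number is the pole order of $\Phi(w)$ along $x_i=0$. Hence the subalgebra of $\mathcal N$ where $c_1=\dots=c_8$ is
$$\mathcal N'=\bigoplus_{d\ge0,\ m\in\mathbb Z}\bigl\{(x_1\cdots x_8)^{d-m}\,\Phi(w):\Phi\in\mathcal I_{d,m}\bigr\}.$$
It is the ring of invariants of a torus acting on $\mathcal N$, so it too is finitely generated.

Choose finitely many bihomogeneous generators, given by forms $\Phi_j\in\mathcal I_{d_j,m_j}$. Call a generator *good* if $\Phi_j|_C\ne0$. By Lemma 4.2(1), there is $\varepsilon>0$ such that
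$$d_j\ge(2+\varepsilon)m_j$$
for all good generators. (This is automatic when $m_j\le0$.)

If $\Phi\in\mathcal I_{d,m}$ does not vanish on $C$, its expression in the generators contains a monomial of bidegree $(d,m)$ involving only good generators. Therefore $d\ge(2+\varepsilon)m$. For $m>1/\varepsilon$ this contradicts Lemma 4.2(2). So $\Bbbk[W]^H$ is not finitely generated.

Finally, let $G$ be one of the classical groups in Theorem C, with its standard subgroup $\mathrm{SL}_{20}$. The root subgroups of $\mathrm{SL}_{20}$ are root subgroups of $G$, so a maximal torus of $G$ normalizes $H$. As an $\mathrm{SL}_{20}$-module, $V$ is a direct summand of the standard module of $G$. Thus $W$ is an $H$-direct summand of a $G$-module $W'$. The restriction map $\Bbbk[W']^H\to\Bbbk[W]^H$ is then surjective, so $\Bbbk[W']^H$ is not finitely generated. ∎
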